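# Mutants of slice knots at every depth of the concordance group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kirk and Livingston proved that the subgroup of the knot concordance group killed by positive mutation contains $\mathbb Z^\infty$. We show that it contains $\mathbb Z^\infty\oplus\mathbb Z_2^\infty$. Such subgroups occur at every level $n\ge2$ of the solvable filtration, at every level $n\ge2$ of the bipolar filtration of topologically slice knots, and in the intersection of all terms of the bipolar filtration. In particular, that intersection is nontrivial.

## 1. Introduction

Let $\mathcal C$ be the smooth knot concordance group and $\mathcal M$ its quotient by positive mutation. Kirk and Livingston [KL] factor Levine's homomorphism as
$$\mathcal C\xrightarrow{\ \phi_1\ }\mathcal M\xrightarrow{\ \phi_2\ }\mathcal G .$$
Their main theorem says that both kernels contain $\mathbb Z^\infty$ and that $\ker\phi_2$ contains $\mathbb Z_2^\infty$. We strengthen the part about $\phi_1$, and make no new claim about $\phi_2$.

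Let $\{\mathcal F_n\}$ be the solvable filtration of $\mathcal C$ [COT1]. Let $\mathcal T\subset\mathcal C$ be the subgroup of topologically slice knots, let $\{\mathcal T_n\}$ be its bipolar filtration [CHH], and put $\mathcal T_\omega=\bigcap_n\mathcal T_n$.

**Previous results on $\ker\phi_1$.** Further nonzero elements were found among pretzel knots [HKL, Mi]. Like those of [KL], they are detected by Casson–Gordon obstructions, which vanish on $\mathcal F_{1.5}$. Piccirillo [Pi] proved that the Conway knot is a nonzero element of $\ker\phi_1\cap\mathcal T$. It has infinite order, by Donatone–Kegel–Lewark–Truöl [DKLT] and Golla–Pinzón-Caicedo [GP]. We know of no earlier example of torsion in $\ker\phi_1$, and no earlier proof that $\ker\phi_1\cap\mathcal T$ has infinite rank.

**Previous results on the filtrations.** With no condition on mutation, the following are known.

- $\mathcal F_n/\mathcal F_{n.5}$ contains $\mathbb Z^\infty\oplus\mathbb Z_2^\infty$ (Cochran–Harvey–Leidy [CHL1, CHL3]).
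- $\mathcal T$ contains $\mathbb Z_2^\infty$ (Hedden–Kim–Livingston [HeKL]), and so does $\mathcal T_0/\mathcal T_1$ (Chen [Ch]).
- $\mathcal T_n/\mathcal T_{n+1}$ contains $\mathbb Z^\infty$ for $n\ge2$ (Cha–Kim [CK]).

**Theorem 1.** *For each $n\ge2$, the kernel of $\phi_1$ contains subgroups $G_a,G_b,G_c$, each isomorphic to $\mathbb Z^\infty\oplus\mathbb Z_2^\infty$, such that*

- *(a) $G_a\subset\mathcal F_n$ and $G_a\cap\mathcal F_{n.5}=0$;*
- *(b) $G_b\subset\mathcal T_n$ and $G_b\cap\mathcal T_{n+1}=0$;*
- *(c) $G_c\subset\mathcal T_\omega$.*

*Every element of these groups is represented by a knot that becomes smoothly slice after finitely many positive mutations.*

Since $\mathcal T\subset\mathcal F_{n.5}$, the group $G_a$ injects into the topological concordance group. To our knowledge, part (c) and the torsion in part (b) are new even without the condition on mutation. Part (c) answers the question in [CK, §1] of whether $\mathcal T_\omega$ is nontrivial.

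The same examples prove a conjecture of T. Kim and Livingston [KiL, §5], that some element of order two in $\mathcal T$ differs from its reverse.

**Theorem 2.** *Infinitely many elements of order two in $\mathcal T_\omega$ differ from their reverses.*

**Method and credit.** Tying $Y\#\overline Y$ into a band of a slice knot gives a positive mutant of a slice knot. This is a doubled form of Kearton's observation [Ke]. We tie such knots at several places. Higher-order signatures force these places to cancel against one another in the Alexander module of a putative slice disk (§5). Heegaard Floer correction terms prevent certain classes from dying in that module (§6). We choose the places so that the two requirements conflict (§§7–8).

Iterated infection, higher-order duality and localization at polynomials come from [COT1, CHL1, CHL2, CHL3]. Combining signatures with correction terms comes from [CHH, CK], and we quote one Floer-theoretic computation from [CK]. Eigenvalues are used to detect string orientation as in [KiL].

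## 2. Background

Knots are oriented, "slice" means smoothly slice, and $U$ is the unknot. Write $K^r$ for the reverse of $K$, $\overline K$ for its mirror image, and $-K=\overline K^{\,r}$. Let $M_K$ be the zero surgery. Put $A(\,\cdot\,)=H_1(\,\cdot\,;\mathbb Q[t^{\pm1}])$ and $A(K)=A(M_K)$. Passing to $-K$ preserves the oriented meridian, and so preserves the action of $t$. Passing to $K^r$ or $\overline K$ inverts it.

### Infection

Let $\eta$ be an oriented unknot with $\operatorname{lk}(\eta,K)=0$. To *infect* $K$ along $\eta$ by $J$, replace a neighborhood of $\eta$ by the exterior of $J$. The meridian of $J$ is glued to the longitude of $\eta$, and the longitude of $J$ to a meridian of $\eta$. Reversing $\eta$ has the same effect as replacing $J$ by $J^r$.

Infection does not change $A(K)$ or its Blanchfield form. A concordance of $J$ induces a concordance of the infected knot that respects this identification of modules. It likewise induces a concordance of any infected link.

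### Fillings

A *filling* of $K$ is a compact connected oriented 4-manifold $W$ with $\partial W=M_K$ such that $H_1(M_K)\to H_1(W)$ is an isomorphism. Its *kernel* is $\ker(A(K)\to A(W))$. Note that $\chi(W)=b_2(W)$. Write $\pi=\pi_1W$, with derived series $\pi^{(k)}$.

A smooth filling is an *$n$-negaton* if a meridian normally generates $\pi$ and $H_2(W)$ has a basis of disjoint embedded surfaces of square $-1$ whose fundamental groups map into $\pi^{(n)}$. Using square $+1$ defines an *$n$-positon*. A knot is *$n$-negative* or *$n$-positive* if it has the corresponding filling, and *$n$-bipolar* if it has both. The group $\mathcal T_n$ consists of the $n$-bipolar classes in $\mathcal T$.

The group $\mathcal F_h$ consists of the knots having a filling called an *$(h)$-solution* [COT1]. A slice disk exterior is a filling of all these kinds, for all indices.

Call a filling *$n$-admissible* if $H_2(W;\mathbb Z[\pi/\pi^{(n)}])$ contains $b_2(W)$ classes $F_i$ whose equivariant intersection matrix is invertible. By their definitions, $n$-negatons, $n$-positons and $(n.5)$-solutions are $n$-admissible. For $n\ge1$ their kernels are isotropic for the Blanchfield form [COT1, Theorem 4.4], [CHH, Theorem 5.8].

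**Gluing** ([CHH, Proposition 3.3] and its proof). Let $K'$ be obtained from $K$ by infection by $J$ along $\eta\in\pi_1(M_K)^{(k)}$, where $k\ge1$. Let $W$ and $V$ be fillings of $K$ and $J$. Glue the surgery solid torus in $\partial V$ to a neighborhood of $\eta$ in $\partial W$. The result $W'$ is a filling of $K'$. By Mayer–Vietoris it has the same kernel as $W$, and $H_2(W')=H_2(W)\oplus H_2(V)$. If $V$ is an $l$-negaton or $l$-positon, the fundamental groups of its surfaces map into $\pi_1(W')^{(k+l)}$.

### Signatures

Let $\Gamma$ be a poly-torsion-free-abelian (PTFA) group. Then $\mathbb Q\Gamma$ is an Ore domain; let $\mathcal K$ be its skew field of fractions.

**Lemma 3.** *Let $W$ be $n$-admissible. Let $\phi:\pi_1W\to\Gamma$ be nontrivial on the meridian, with $\Gamma$ PTFA and $\Gamma^{(n)}=1$. Then the $F_i$ form a basis of $H_2(W;\mathcal K)$.*

*Proof.* By [COT1, Propositions 2.9 and 2.11], $H_0$ and $H_1$ with $\mathcal K$ coefficients vanish for $W$ and for $\partial W$. By duality $H_3(W;\mathcal K)=0$. So $H_2(W;\mathcal K)$ has dimension $\chi(W)=b_2(W)$. The $F_i$ are independent because their intersection matrix is invertible. ∎

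The von Neumann invariant $\rho(M,\phi)$ equals $\sigma^{(2)}(W,\phi)-\sigma(W)$ whenever $(M,\phi)$ bounds $(W,\phi)$. We use three facts. In them, $\Gamma$ is PTFA and $\phi$ is nontrivial on the meridian.

**(R1)** There is a constant $\kappa(K)$ with $|\rho(M_K,\phi)|\le\kappa(K)$ for all $\phi$ [CG].

**(R2)** If $\Gamma^{(n+1)}=1$ and $\phi$ extends over an $(n.5)$-solution or an $(n+1)$-negaton, then $\rho(M_K,\phi)=0$. For solutions this is [COT1, Theorem 4.2]. For negatons, Lemma 3 shows that both signatures equal $-b_2(W)$.

**(R3)** Let $K'$ be obtained from $K$ by infection by knots $J_i$ along curves $\eta_i$. Suppose that $\phi:\pi_1M_{K'}\to\Gamma$ has abelian image on the exterior of each $J_i$. Then $\phi$ induces a homomorphism $\phi_0$ on $\pi_1M_K$, and
$$\rho(M_{K'},\phi)=\rho(M_K,\phi_0)+\sum_{\phi(\eta_i)\ne1}\rho_0(J_i).$$
Here $\rho_0$ is the average of the Levine–Tristram signature function [COT2, Proposition 3.2], [CHL1, Lemma 2.3].

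## 3. A duality lemma

We need a form of higher-order Blanchfield duality that keeps track of annihilators. On a group ring, the bar denotes the involution $\gamma\mapsto\gamma^{-1}$.

**Lemma 4.** *Let $W$ be $n$-admissible, and let $\Gamma=\pi/N$ be PTFA with $\pi^{(n)}\subset N\subset\pi^{(1)}$. Let $X\subset\partial W$ be the exterior of a knot $J$. Suppose that $\pi_1X$ has abelian image in $\Gamma$, and that the meridian of $J$ maps to $g\ne1$.*

*Let $a,b\subset X$ be disjoint null-homologous curves whose classes in $A(J)$ have nonzero Blanchfield pairing. Suppose that $ta=\lambda a$, with $\lambda\in\mathbb Q_{>0}$.*

*Let $G\subset\Gamma$ be an abelian subgroup containing $g$, and let $\theta:\mathbb QG\to\mathbb R$ be a ring homomorphism with $\theta(g)=\lambda$. If $s,s'\in\mathbb QG$ satisfy $sa=s'b=0$ in $H_1(W;\mathbb Q\Gamma)$, then*
$$\theta(s)\,\theta(\overline{s'})=0.$$
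*In particular, $a$ and $b$ are not both zero in $H_1(W;\mathbb Q\Gamma)$.*

*Proof.* Work with rational chains in the $\Gamma$-cover and the pairing $\langle x,y\rangle=\sum_\gamma(x\cdot\gamma y)\gamma$. It satisfies $\langle sx,s'y\rangle=s\langle x,y\rangle\overline{s'}$.

The preimage of $X$ is a disjoint union of copies of its infinite cyclic cover. Lift $a$ and $b$ to the copy whose deck transformation is $g$, and choose there a 2-chain $c$ with $\partial c=(g-\lambda)a$. The pairing in the boundary is $\langle c,b\rangle=p(g)$, where $p(t)/(t-\lambda)$ represents the classical Blanchfield pairing of $a$ and $b$. Hence $p(\lambda)\ne0$.

Choose 2-chains $\xi,\zeta$ in the cover of $W$ with $\partial\xi=sa$ and $\partial\zeta=s'b$. By admissibility, we can add a combination of the $F_i$ to $\xi$ so that $\langle\xi,F_i\rangle=0$ for all $i$. Then
$$z=(g-\lambda)\xi-sc$$
is an absolute cycle orthogonal to every $F_i$. By Lemma 3 it is zero over $\mathcal K$. Therefore
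$$0=\langle z,\zeta\rangle=(g-\lambda)\langle\xi,\zeta\rangle\pm s\,p(g)\,\overline{s'}.$$
Discard the terms supported outside $G$, which is a left $\mathbb QG$-linear operation, and apply $\theta$. This gives $\theta(s)p(\lambda)\theta(\overline{s'})=0$.

For the last assertion, take $G=\langle g\rangle$ and $s=s'=1$. ∎

## 4. Decorated knots

Fix $n\ge2$ from now on.

For $m\ge1$, let $R_m$ be the standard genus one knot with two unknotted, untwisted bands and Seifert matrix $\left(\begin{smallmatrix}0&m+1\\ m&0\end{smallmatrix}\right)$. We take $R=R_1$ to be $9_{46}$ as drawn in [CK]. The meridians $\alpha,\beta$ of the bands form a $\mathbb Q$-basis of $A(R_m)$, with
$$t\alpha=\lambda_m\alpha,\qquad t\beta=\lambda_m^{-1}\beta,\qquad\lambda_m=\frac{m+1}{m}.$$
They have nonzero Blanchfield pairing with each other.

Let $R_m(K,K')$ denote infection by $K$ along $\alpha$ and by $K'$ along $\beta$. Cutting one band by a saddle move leaves two untwisted parallel copies of the knot in the other band. If that knot is slice, we obtain a slice disk for $R_m(K,K')$. The meridian of the cut band is null-homotopic in the disk exterior, and by isotropy it spans the kernel.

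### The companions

Let $T_w$ be the sum of $w$ right-handed trefoils. It is 0-positive [CHH, Proposition 3.1], and $\rho_0(T_w)=-4w/3$.

To each $m$ we will assign positive even *weights* $u=u_m$ and $v=v_m$. Put $C_1=R(T_u,\overline{T_v})$ and $C_{k+1}=R(C_k,C_k)$, and define
$$Y_m=\begin{cases}R_m(T_u,\overline{T_v})&n=2,\\ R_m(C_{n-2},\overline{C_{n-2}})&n\ge3,\end{cases}\qquad\qquad J_m=Y_m\#\overline{Y_m}.$$
Since $J_m=\overline{J_m}$, we have $J_m^r=-J_m$.

The knot $R_m(T_u,\overline{T_v})$ arises from the slice knot $R_m(U,\overline{T_v})$ by a 0-positive infection. It also arises from the slice knot $R_m(T_u,U)$ by a 0-negative infection. So it is 1-bipolar, as observed in [CHH, §3]. By gluing, $J_m$ is $(n-1)$-bipolar.

### Sites and pieces

A *crossing disk* for a knot is an embedded disk meeting it transversely in two interior points of opposite sign.

Start with a slice knot $S$, called the *seed*, and finitely many disjoint crossing disks. Orient their boundaries and give each boundary a *label* $m\ge1$. We call these curves *sites*. Infect along each site by $J_m$, where $m$ is its label. The result $K$ is a *decorated knot*, and $A(K)=A(S)$.

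Sums and reverses of decorated knots are decorated. So are inverses, because $-J_m=J_m^r$.

The manifold $M_K$ contains nested knot exteriors, which we call *pieces*.

- The pieces of level 1 are the exteriors of the $J_m$.
- Each of these contains four pieces of level 2, called *branches*, one for each band of $Y_m\#\overline{Y_m}$.
- For $2\le k<n$, each piece of level $k$ contains two pieces of level $k+1$.
- The pieces of level $n$ are called *leaves*. A *$u$-leaf* is the exterior of $T_u$ or its mirror image, and similarly for a *$v$-leaf*.

The group of a piece is normally generated by its meridian. It therefore lies in the commutator subgroup of the preceding piece. In particular, the group of a level $k$ piece maps into $\pi_1(M_K)^{(k)}$.

A branch has *sign* $\epsilon=\pm1$ if its meridian has eigenvalue $\lambda_m^\epsilon$ in $A(J_m)$. Mirroring inverts eigenvalues. So for $n\ge3$, up to string orientation, both positive branches are exteriors of $C_{n-2}$ and both negative branches are exteriors of $\overline{C_{n-2}}$. For $n=2$, the positive branches come from $T_u,T_v$ and the negative ones from their mirror images. In either case:

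> **(∗)** Among the leaves in branches of a fixed label and sign, all $u$-leaves have the same handedness, and so do all $v$-leaves.

Replacing the $v$-leaves by unknot exteriors makes every $J_m$ slice. Let $K^\circ$ be the slice knot obtained from $K$ by replacing all leaves by unknot exteriors.

**Lemma 5.** *A decorated knot becomes slice after one positive mutation at each site. It is $n$-bipolar and lies in $\mathcal F_n$.*

*Proof.* Infection at a site ties two oppositely oriented parallel strands first into $Y_m$ and then into $\overline{Y_m}$. Enclose the second of these tangles in a ball, with its four endpoints in a plane. Rotate the ball by a half turn about the axis perpendicular to that plane.

This exchanges the two incoming endpoints, so it is a positive mutation. It turns the doubled long knot end over end, so it replaces $\overline{Y_m}$ by $\overline{Y_m}^{\,r}=-Y_m$. After doing this at every site, all companions are slice, and the knot is concordant to its seed.

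Bipolarity follows by gluing. Finally, $K$ arises from the slice knot $K^\circ$ by infection along curves in the $n$th derived subgroup, using knots of Arf invariant zero. Hence $K\in\mathcal F_n$ by [COT2, Proposition 3.1]. ∎

Let $\ell(K)$ be the number of leaves. Call $K$ *heavy* if every label $m$ of $K$ satisfies
$$u_m>\kappa(K^\circ),\qquad v_m>(\ell(K)+1)\,u_m .$$
Neither $K^\circ$ nor $\ell(K)$ depends on the weights. So any family of decorated knots with pairwise disjoint sets of labels can be made heavy simultaneously.

## 5. The signature obstruction

A site $\eta$ of a decorated knot $L$ defines a class in $A(L)$, up to a power of $t$. Let $P'\subset A(L)$ be a submodule. We say that $\eta$ is *paired modulo $P'$* if
$$\eta+t^k\eta'\in P'$$
for some integer $k$ and some site $\eta'$ with the same label. We allow $\eta'=\eta$, so an unpaired site is nonzero modulo $P'$.

**Proposition 6.** *Let $L=L_0\#L_1\#\cdots\#L_e$ be a sum of decorated knots, with $L_0$ heavy. Let $W_0$ be an $(n.5)$-solution or an $(n+1)$-negaton for $L$, with kernel $P$. For $j\ge1$, let $P_j\subset A(L_j)$ be the kernel of any slice disk exterior for the seed of $L_j$. Then every site of $L_0$ is paired modulo $P'=P+P_1+\dots+P_e$.*

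*Proof.* Suppose that a site $\eta$ of $L_0$, with label $m$, is unpaired.

**Step 1: a filling of $L_0$.** For $j\ge1$, let $L_j'$ be obtained from $L_j$ by unknotting the $v$-leaves. Its companions are slice, so it has a slice disk exterior with kernel $P_j$. Glue on a 0-positon or 0-negaton for each $v$-leaf. This gives an $n$-admissible filling $V_j$ of $L_j$ with kernel $P_j$.

Let $E$ be the standard cobordism between $\bigsqcup_jM_{L_j}$ and $M_L$. It is formed by gluing the products $M_{L_j}\times I$ along neighborhoods of meridians. Mayer–Vietoris gives
$$H_1(E)=\mathbb Z,\qquad\chi(E)=0,\qquad A(E)=\bigoplus_jA(L_j)=A(L).$$
Also $H_2(E)$ comes from the boundary. For PTFA coefficients that are nontrivial on the meridian, each $M_{L_j}$ and each meridian is $\mathcal K$-acyclic, and hence so is $E$. Thus the ordinary and $L^2$ signatures of $E$ vanish.

With suitable orientations, put
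$$W=W_0\cup E\cup V_1\cup\dots\cup V_e .$$
This is a filling of $L_0$. Euler characteristics give $b_2(W)=b_2(W_0)+\sum b_2(V_j)$, so the classes from $W_0$ and the $V_j$ show that $W$ is $n$-admissible. By Mayer–Vietoris, the kernel of $A(L)\to A(W)$ is $P'$.

We regard the pieces of every $M_{L_j}$ as subsets of $W$.

**Step 2: selecting one label and one sign.** Put
$$\pi=\pi_1W,\qquad N_1=[\pi,\pi],\qquad N_2=\ker\big(N_1\to H_1(N_1;\mathbb Q)\big).$$
The group $G=N_1/N_2$ embeds in $A(W)$, and conjugation acts on it by powers of $t$. Write $G$ multiplicatively, and let $g\in G$ be the class of $\eta$. Since $\eta$ is unpaired, no site with label $m$ is conjugate to $g^{-1}$ in $\pi/N_2$. In particular $g\ne1$.

For $\epsilon=\pm1$, let $\Omega_\epsilon\subset\mathbb QG$ be the multiplicative set generated by the elements
$$h-\lambda_l\qquad(h\in G,\ l\ge1),$$
omitting those for which $l=m$ and $h$ is conjugate to $g^\epsilon$. This set is commutative and invariant under conjugation. So the $\Omega_\epsilon$-torsion elements of
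$$H=H_1(N_2;\mathbb Q)=H_1(W;\mathbb Q[\pi/N_2])$$
form a submodule $H_\epsilon$.

Extend $g$ to a basis of $G\otimes\mathbb Q$. Define a homomorphism $\theta:G\to\mathbb R_{>0}$ by sending $g$ to $\lambda_m$ and the other basis elements to algebraically independent positive numbers.

If $\theta(h)=\lambda_l$, then $h=g^x$ for some rational $x$, and $\lambda_m^x=\lambda_l$. Both $\lambda_m$ and $\lambda_l$ exceed 1, and neither is a proper power in $\mathbb Q$. Hence $h=g$ and $l=m$. Extending $\theta$ to $\mathbb QG$, we conclude that
$$\theta(s)\,\theta(\overline{s'})\ne0\qquad\text{for all }s\in\Omega_{+1},\ s'\in\Omega_{-1}.$$

Apply Lemma 4 with $\Gamma=\pi/N_2$ to the level 1 piece at $\eta$, taking $a,b$ to be the band meridians of $Y_m$. It shows that $a\notin H_{+1}$ or $b\notin H_{-1}$. Fix a sign $\epsilon$ for which this happens, and define
$$N_3=\ker(N_2\to H/H_\epsilon).$$
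Then some branch of $M_{L_0}$ has its meridian outside $N_3$.

We claim that every branch of any $M_{L_j}$ whose meridian is outside $N_3$ has label $m$ and sign $\epsilon$. Consider a branch of sign $\epsilon'$ at a site with label $l$ and class $h\in G$. Inclusion induces a map $A(J_l)\to H$ under which $t$ acts as $h$. So $h^{\epsilon'}-\lambda_l$ annihilates the meridian of the branch.

If that meridian is not in $H_\epsilon$, then $l=m$ and $h^{\epsilon'}$ is conjugate to $g^\epsilon$. Since $h$ is not conjugate to $g^{-1}$, we get $\epsilon'=\epsilon$. This proves the claim.

**Step 3: reaching a leaf.** For $3\le k\le n$, put $N_{k+1}=\ker(N_k\to H_1(N_k;\mathbb Q))$. Each $N_k$ is normal in $\pi$, and each $N_k/N_{k+1}$ is torsion-free abelian. Hence $\pi/N_k$ is PTFA and $\pi^{(k)}\subset N_k$.

We show by induction that for $2\le k\le n$, some level $k$ piece of $M_{L_0}$ has its meridian outside $N_{k+1}$. Step 2 gives the case $k=2$.

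Given such a piece with $k<n$, its group lies in $N_k$ and so has abelian image in $\pi/N_{k+1}$. Apply the last assertion of Lemma 4 to its two band meridians. One of them is nonzero in $H_1(N_{k+1};\mathbb Q)$, and so lies outside $N_{k+2}$. This completes the induction.

Let $\phi:\pi\to\pi/N_{n+1}$ be the quotient map. Say that a leaf *survives* if $\phi$ is nontrivial on its meridian. We have shown that some leaf of $L_0$ survives.

If a branch has its meridian in $N_3$, then its leaves have meridians in $N_3^{(n-2)}\subset N_{n+1}$. So all surviving leaves, in all the $L_j$, lie in branches of label $m$ and sign $\epsilon$.

**Step 4: the contradiction.** By (R2) and the vanishing of the signatures of $E$,
$$\sum_{j=0}^e\rho(M_{L_j},\phi)=\rho(M_L,\phi)=0 .$$
Every leaf has abelian image under $\phi$. Apply (R3) to all leaves of $L_0$, and to the $v$-leaves of $L_j$ for $j\ge1$. The induced homomorphism on $M_{L_j'}$ extends over the slice disk exterior inside $V_j$, so its $\rho$-invariant is zero.

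Using (∗) and (R1), we obtain
$$\tfrac43\,|\,n_uu_m\pm n_vv_m\,|\le\kappa(L_0^\circ).$$
Here $n_u\le\ell(L_0)$ counts the surviving $u$-leaves of $L_0$, and $n_v$ counts all surviving $v$-leaves. They are not both zero. Since $L_0$ is heavy,
$$|n_uu_m\pm n_vv_m|\ge u_m>\kappa(L_0^\circ).$$
This is a contradiction. ∎

## 6. The correction term obstruction

Let $D$ be the untwisted positive Whitehead double of the right-handed trefoil. It is topologically slice [FQ], and it is $k$-positive for every $k$ [CHH, §3]. Put
$$Z=R(U,D).$$
A *positive block* is $Z$ or $Z^r$, and a *negative block* is $\overline Z$ or $-Z$. Each block has curves $\alpha$ and $\beta$, with eigenvalues $2$ and $1/2$ in some order. Its *standard* slice disk is obtained by cutting the band that contains the Whitehead double, and has kernel $\langle\beta\rangle$.

Let $S$ be a sum of blocks and $q$ an odd prime. The first homology of the branched cover $\Sigma_q(S)$ is a sum of copies of $\mathbb Z/(2^q-1)$. So $\Sigma_q(S)$ has a unique spin structure $\mathfrak s_0$. For $z\in H_1(M_S;\mathbb Z[t^{\pm1}])$, let $\hat z$ be the Poincaré dual of its image in $H_1(\Sigma_q(S))$. Put
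$$d_q(S,z)=d(\Sigma_q(S),\mathfrak s_0+\hat z),$$
where $d$ is the Ozsváth–Szabó correction term. It is additive under connected sum [OS]. We use two published results.

**(D1)** If $W$ is a 1-negaton for $S$ and $z$ dies in $H_1(W;\mathbb Z[t^{\pm1}])$, then $d_q(S,z)\ge0$. For a 1-positon, $d_q(S,z)\le0$.

This is [CHH, Theorems 6.2 and 6.5] in the form recalled in [CK, §5]. The inequality holds on the kernel of the map from $H_1(\Sigma_q(S))$ to the first homology of the branched cover associated with $W$. The image of $z$ lies in that kernel.

**(D2)** For every odd prime $q$, $\ d_q(Z,2^{q-1}\alpha)<0$ [CK, Theorem 5.4].

Apply (D1) to the standard slice disk of $Z$. Apply it also to the 1-positon obtained by gluing a 0-positon for $D$ to the slice disk exterior of $R$ in which $\alpha$ dies. For all integers $k$ we get
$$d_q(Z,k\beta)=0,\qquad d_q(Z,k\alpha)\le0.\tag{1}$$

**Proposition 7.** *Let $L$ be a decorated knot whose seed $S$ is a sum of blocks. Let $B\subset A(L)$ be the span of the $\beta$-curves of all the blocks. If $P$ is the kernel of a 1-negaton for $L$, then the $\alpha$-curves of the positive blocks are $\mathbb Q$-linearly independent in $A(L)/(P+B)$. The same holds for 1-positons and negative blocks.*

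*Proof.* The second statement is the mirror image of the first, so we prove the first.

Infect $L$ along a parallel of each site by the corresponding 0-negative knot $-J_m$. Gluing gives a 1-negaton with kernel $P$ for the resulting knot. All its companions $J_m\#-J_m$ are slice. Attaching the exterior of the induced concordance gives a 1-negaton $W$ for $S$ with kernel $P$.

Suppose there is a linear relation. Then $P$ contains a combination of $\beta$-curves and $\alpha$-curves of positive blocks, in which some such $\alpha_0$ has nonzero coefficient. Project this combination to the eigenspace containing $\alpha_0$. The result lies in $P$ and has the form
$$z=c_0\alpha_0+\sum_{j\ge1}c_j\gamma_j,\qquad c_0\ne0 .$$
The curves in this sum lie in distinct blocks. Each $\gamma_j$ is either a $\beta$-curve or the $\alpha$-curve of a positive block.

After multiplying by an integer, we may assume that the $c_j$ are integers and that $z$ dies in $H_1(W;\mathbb Z[t^{\pm1}])$.

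Choose an odd prime $q>|c_0|$. Every prime factor of $2^q-1$ is congruent to 1 modulo $q$, so $c_0$ is invertible modulo $2^q-1$. Choose $k$ with $kc_0\equiv2^{q-1}$ modulo $2^q-1$. Additivity, (D2) and (1) give $d_q(S,kz)<0$. This contradicts (D1). ∎

## 7. The examples

Let $Q$ be $R\#-R$ or $R\#\overline R$. For each band, fix a product neighborhood of a meridian disk. It contains as many parallel meridian disks as we need. To *cut* the band means to remove it within this neighborhood by a saddle move.

When a Whitehead double is tied into a band, we tie it at a separate meridian disk that all the constructions below avoid. Sites for $Q$ thus also give sites for $Z\#-Z$ or $Z\#\overline Z$.

### Triples

**Lemma 8.** *Let $x,y\in A(Q)$ be the classes of the meridians of two different bands, each multiplied by any unit $\pm t^k$. There are three sites with classes*
$$-x,\qquad x+y,\qquad-y$$
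*and the following property. Once either of the two bands is cut, infection along all three sites by the same $J_m$ does not change the concordance class of the resulting link.*

We call these sites the *triple* $(x,y)$.

*Proof.* Inside a small ball, bend a trivial arc of $Q$ into a hairpin. Take three parallel thin strips $\delta_1,\delta_2,\delta_3$, stacked in this order. Each is pierced near its two ends by the two legs of the hairpin. These are crossing disks.

Choose an arc from the middle part of $\delta_1,\delta_2$ to the boundary of a meridian disk of the first band. Push a finger of these two strips, together with the region between them, along the arc and across that disk. The two strips now encircle the first band. At a different place along the strips, do the same with $\delta_2,\delta_3$ and the second band.

Each finger move is an ambient isotopy applied to the strips but not to $Q$. Its support meets $Q$ only in the part removed when the corresponding band is cut. The resulting strips are again disjoint crossing disks.

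Their boundaries represent the commutators $[\mu,w_1]$, $[\mu,w_1w_2]$ and $[\mu,w_2]$. Here $\mu$ is a meridian of $Q$, and $w_i$ is a conjugate of the meridian of the $i$th band or of its inverse. The class of $[\mu,w]$ in $A(Q)$ is $(t-1)w$.

We can change the sign of the class of $w_i$ by giving the finger a half twist. We can multiply it by any power of $t$ by winding the arc around $Q$. Also, $t-1$ acts as $1$ on the $2$-eigenspace and as $-t$ on the $1/2$-eigenspace. So we can arrange that the three classes are $x$, $x+y$ and $y$. Now reverse the orientations of $\partial\delta_1$ and $\partial\delta_3$.

Suppose that the first band is cut. The first finger move can then be undone in the complement of the link. The curves $\partial\delta_2$ and $\partial\delta_3$ become parallel, with opposite orientations. Infection along both is infection along one curve by the slice knot $J_m\#J_m^r$, so up to concordance we may discard them.

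The remaining curve $\partial\delta_1$ now bounds a disk that passes over the tip of the hairpin and misses the link. Infection along it has no effect. The argument for the second band is symmetric. ∎

A triple lies near the union of a point of $Q$, two arcs and two meridian disks. By using distinct points, distinct parallel disks and generic arcs, we can place any finite number of triples disjointly. The proof then applies to each triple in the presence of the other infections.

### Symmetrization

Place $Q=R\#-R$ so that it is invariant under the point reflection $f(p)=-p$ of $\mathbb R^3\cup\{\infty\}$. To do so, tie $R$ into the positive half of a line through the origin, and tie its reflection into the negative half.

The map $f$ reverses the orientations of both $S^3$ and $Q$. It rotates a meridian around the origin by a half turn. So it has a lift $\tilde f$ to the infinite cyclic cover with $\tilde f^{\,2}=t$. Put $\alpha'=\tilde f\alpha$ and $\beta'=\tilde f^{-1}\beta$. These are classes of the band meridians of $-R$, and
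$$\tilde f\alpha'=2\alpha,\qquad\tilde f^{-1}\beta'=2\beta.\tag{2}$$

To *symmetrize* a collection of sites, first place their disks disjointly from all their images under $f$, by general position as above. Then, for each site $\eta$, add the site $f(\eta)$ with the reversed orientation and the same label.

This amounts to infecting along $f(\eta)$ by $J_m^r=-J_m$. Hence $f$ extends to a diffeomorphism from the decorated knot to its inverse. The same holds for the seed $Z\#-Z$, with $D$ and $-D$ tied in symmetric positions. A symmetrized decorated knot therefore has order at most two in $\mathcal C$.

Let $(x,x')$ be $(\alpha,\alpha')$ or $(\beta,\beta')$, and let $\epsilon=\pm1$. By (2), the six sites of the symmetrized triple $(x,\epsilon x')$ have classes
$$-x,\quad x+\epsilon x',\quad-\epsilon x',\quad x',\quad-(x'+2\epsilon x),\quad2\epsilon x.\tag{3}$$
Symmetrizing the band meridian $x$, regarded as a single site, gives two sites with classes $x$ and $-x'$.

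**Lemma 9.** *Map $A(Q)$ to any $\mathbb Q[t^{\pm1}]$-module, and consider pairing of sites in that module.*

1. *If $x$ and $x'$ both have nonzero image, then one of the two symmetrized triples $(x,\pm x')$ contains a site paired with none of its six sites.*
2. *If exactly one of them has nonzero image, then one of the two sites $x,-x'$ is paired with neither of the two.*

*Proof.* On the span of $x$ and $x'$, the element $t$ acts as the scalar $2$ or $1/2$. So paired classes differ by a factor $-2^k$. Statement 2 follows at once.

For statement 1, choose a $\mathbb Q$-linear functional taking the images of $x,x'$ to nonzero coprime integers $a,b$. Choose $\epsilon$ with $\epsilon ab>0$. The absolute values of the functional on the list (3) are
$$|a|,\quad|a|+|b|,\quad|b|,\quad|b|,\quad2|a|+|b|,\quad2|a|.$$
If $b$ is even, then $|a|+|b|$ is odd. If $b$ is odd, then $2|a|+|b|$ is odd. In either case this odd number is at least 3 and is coprime to the other five entries. So the corresponding site is paired with no other site in the list. Being nonzero, it is not paired with itself. ∎

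### Six types of knots

In the following table, each listed single site or triple receives its own label. All sites of a triple share that label, as do their symmetric images. In type $c_\infty$, the curve $\overline\alpha$ is the $\alpha$-curve of $\overline Z$; it has eigenvalue $1/2$.

| Type | Seed | Single sites | Triples | Symmetrized |
|---|---|---|---|---|
| $a_\infty$ | $R$ | $\alpha,\ \beta$ | none | no |
| $a_2$ | $R\#-R$ | $\alpha,\ \beta$ | $(\alpha,\pm\alpha'),\ (\beta,\pm\beta')$ | yes |
| $b_\infty$ | $Z$ | $\alpha$ | none | no |
| $b_2$ | $Z\#-Z$ | $\alpha$ | $(\alpha,\pm\alpha')$ | yes |
| $c_\infty$ | $Z\#\overline Z$ | none | $(\alpha,\overline\alpha)$ | no |
| $c_2$ | $Z\#-Z$ | none | $(\alpha,\pm\alpha')$ | yes |

By Lemma 5, all these knots lie in $\ker\phi_1\cap\mathcal F_n$ and are $n$-bipolar.

**Lemma 10.** *Knots of types $b_\infty$ and $b_2$ lie in $\mathcal T_n$. Knots of types $c_\infty$ and $c_2$ lie in $\mathcal T_\omega$.*

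*Proof.* For the $b$ types, replace the Whitehead doubles by unknots. This preserves the topological concordance class. Then cut the $\alpha$-band of each block. The single sites become trivial, and by Lemma 8 the resulting link is concordant to an unlink. So the original knot is topologically slice.

Let $K$ be of a $c$ type. Let $K'$ be obtained by replacing $D$ by the unknot in the first block only. Cut the $\alpha$-band of that block. Every triple, including every symmetric image, involves this band. By Lemma 8, the resulting link is concordant to the split union of an unknot and the second block. That link is slice, so $K'$ is slice.

The knot $K$ is an infection of $K'$ by $D$. Hence $K$ is topologically slice, and it is $k$-positive for every $k$.

Every triple also involves the $\alpha$-band of the second block. The same argument therefore exhibits $K$ as an infection of a slice knot by a mirror image of $D$. So $K$ is $k$-negative for every $k$. ∎

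## 8. Proofs of the theorems

*Proof of Theorem 1.* Fix one of the letters $a,b,c$. Choose infinitely many knots $K_i$ of its type $\infty$ and infinitely many knots $K_i'$ of its type $2$, with pairwise disjoint sets of labels. Choose the weights so that all are heavy. Since $2K_i'=0$, these knots define a homomorphism
$$\mathbb Z^\infty\oplus\mathbb Z_2^\infty\longrightarrow\ker\phi_1 .$$
By Lemmas 5 and 10, its image lies in $\mathcal F_n$, $\mathcal T_n$ or $\mathcal T_\omega$ respectively. Lemma 5 also gives the last sentence of the theorem.

Up to sign, a nonzero element of $\mathbb Z^\infty\oplus\mathbb Z_2^\infty$ gives a sum $L=L_0\#\cdots\#L_e$ of these knots and their inverses, of one of two forms.

- **(I)** $L_0=K_i$, and every summand that shares a label with $L_0$ is a copy of $K_i$.
- **(II)** $L_0=K_i'$, and no other summand shares a label with $L_0$.

Suppose that $L$ has an $(n.5)$-solution in case (a), has an $(n+1)$-negaton in case (b), or has a slice disk exterior in case (c). Let $P$ be the kernel of this filling. In each case we find a site of $L_0$ that contradicts Proposition 6. A subscript $j$ on a curve refers to the summand $L_j$.

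**Case (a).** It suffices to find a site of $L_0$ that is unpaired modulo $P$. Indeed, all sites with its label lie in one eigenspace. Each seed has a slice disk whose kernel is the other eigenspace. With this choice of the $P_j$, the site remains unpaired modulo $P+\sum P_j$.

In form (I), suppose that both $\alpha_0$ and $\beta_0$ are paired. Then $P$ contains elements
$$\alpha_0+2^k\alpha_j\qquad\text{and}\qquad\beta_0+2^l\beta_{j'},$$
where $L_j$ and $L_{j'}$ are copies of $L_0$, possibly $L_0$ itself. Their Blanchfield pairing is a positive rational multiple of that of $\alpha$ and $\beta$, so it is nonzero. This contradicts the isotropy of $P$.

In form (II), isotropy shows that at least one of $\alpha_0,\alpha_0',\beta_0,\beta_0'$ is not in $P$. Lemma 9 then gives an unpaired site.

**Setup for cases (b) and (c).** Use the standard slice disks of the blocks, so that $P_j\subset B$. It suffices to find a site of $L_0$ that is unpaired modulo $P+B$. We work in $A(L)/(P+B)$. By Proposition 7, the $\alpha$-curves of the positive blocks are linearly independent there.

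**Case (b).** In form (I), the sites with the label of $\alpha_0$ are $\alpha$-curves of distinct positive blocks. By independence, $\alpha_0$ is unpaired. In form (II), we have $\alpha_0\ne0$, so one of the two statements of Lemma 9 gives an unpaired site.

**Case (c).** A slice disk exterior is both a 1-negaton and a 1-positon. So Proposition 7 also shows that the $\alpha$-curves of the negative blocks are nonzero in the same quotient.

In form (II), both $\alpha_0$ and $\alpha_0'$ are nonzero. Statement 1 of Lemma 9 gives an unpaired site.

In form (I), consider the site $\alpha_0+\overline\alpha_0$. It has nonzero components in both eigenspaces, so it is not paired with any site $-\alpha_j$ or $-\overline\alpha_j$. A pairing with a site $\alpha_j+\overline\alpha_j$ would give $\alpha_0+2^k\alpha_j=0$, contrary to independence. So this site is unpaired.

In every case Proposition 6 is contradicted. The homomorphism is therefore injective, and its image has the stated properties. ∎

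*Proof of Theorem 2.* Let $K$ be one of the knots $K_i'$ of type $c_2$. These represent distinct elements of order two in $\mathcal T_\omega$.

If $K^r$ were concordant to $K=-K$, then $L=K\#K^r$ would be slice. Let $P$ be the kernel of a slice disk exterior. As in case (c), Proposition 7 and Lemma 9 give a site of $K$ that is paired modulo $P+B$ with no site of $K$.

This site is nonzero modulo $P+B$ and lies in the $2$-eigenspace. All sites of $K^r$ lie in the $1/2$-eigenspace. So the site is unpaired in $L$, contradicting Proposition 6. ∎

## References

- [CG] J. Cheeger and M. Gromov, *Bounds on the von Neumann dimension of $L^2$-cohomology and the Gauss–Bonnet theorem for open manifolds*, J. Differential Geom. 21 (1985).
- [Ch] W. Chen, *A note on 0-bipolar knots of concordance order two*, arXiv:1712.09622.
- [CHH] T. Cochran, S. Harvey and P. Horn, *Filtering smooth concordance classes of topologically slice knots*, Geom. Topol. 17 (2013).
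- [CHL1] T. Cochran, S. Harvey and C. Leidy, *Knot concordance and higher-order Blanchfield duality*, Geom. Topol. 13 (2009).
- [CHL2] T. Cochran, S. Harvey and C. Leidy, *Primary decomposition and the fractal nature of knot concordance*, Math. Ann. 351 (2011).
- [CHL3] T. Cochran, S. Harvey and C. Leidy, *2-torsion in the $n$-solvable filtration of the knot concordance group*, Proc. London Math. Soc. 102 (2011).
- [CK] J. C. Cha and M. H. Kim, *The bipolar filtration of topologically slice knots*, Adv. Math. 388 (2021), 107868.
- [COT1] T. Cochran, K. Orr and P. Teichner, *Knot concordance, Whitney towers and $L^2$-signatures*, Ann. of Math. 157 (2003).
- [COT2] T. Cochran, K. Orr and P. Teichner, *Structure in the classical knot concordance group*, Comment. Math. Helv. 79 (2004).
- [DKLT] C. Donatone, M. Kegel, L. Lewark and P. Truöl, *The Conway knot has infinite concordance order*, arXiv:2606.30422.
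- [FQ] M. Freedman and F. Quinn, *Topology of 4-manifolds*, Princeton University Press, 1990.
- [GP] M. Golla and J. Pinzón-Caicedo, *The Conway knot has infinite order in smooth concordance*, arXiv:2609.22378.
- [HeKL] M. Hedden, S.-G. Kim and C. Livingston, *Topologically slice knots of smooth concordance order two*, J. Differential Geom. 102 (2016).
- [HKL] C. Herald, P. Kirk and C. Livingston, *Metabelian representations, twisted Alexander polynomials, knot slicing, and mutation*, Math. Z. 265 (2010).
- [Ke] C. Kearton, *Mutation of knots*, Proc. Amer. Math. Soc. 105 (1989).
- [KiL] T. Kim and C. Livingston, *Knot reversal acts non-trivially on the concordance group of topologically slice knots*, arXiv:1904.12014.
- [KL] P. Kirk and C. Livingston, *Concordance and mutation*, Geom. Topol. 5 (2001), 831–883.
- [Mi] A. N. Miller, *Distinguishing mutant pretzel knots in concordance*, J. Knot Theory Ramifications 26 (2017).
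- [OS] P. Ozsváth and Z. Szabó, *Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary*, Adv. Math. 173 (2003).
- [Pi] L. Piccirillo, *The Conway knot is not slice*, Ann. of Math. 191 (2020).
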